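\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A quantitative inequality for area-minimizing cones in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\C\subset\R^N$ be an $n$-dimensional area-minimizing cone whose support is smooth away from the origin. The codimension and the multiplicities are arbitrary. We show that there are $c>0$ and $p<\infty$ with
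\[
 \frac{\|S\|(\overline B_R)-\|\C\|(\overline B_R)}{R^n}
 \geq c\,\min\left\{\frac{\F(S-\C)}{R^{n+1}},1\right\}^p
\]
for every integral cycle $S$ that equals $\C$ outside $\overline B_R$. Here $\F$ is the flat distance. The infimum of the admissible exponents is $\max\{2,2\kappa_\C/(n+1)\}$, where $\kappa_\C$ is the supremum of the rates at which other entire minimizers approach $\C$. The quadratic inequality known for hypercones therefore fails in codimension two. For $q$ complex lines in $\mathbb C^2$ the exponent is $\max\{2,2q/3\}$.

No foliation is available in this setting. We use instead a convexity formula for the squared distance from an almost minimizing current to the cone. Almgren's approximation controls its errors. The formula also shows that $\kappa_\C$ is finite, which is a unique continuation theorem at infinity.
\end{abstract}

\section{Introduction}

A compactly supported change of an area-minimizing cone cannot lower its mass. One would like to know how far the change can move the cone when it raises the mass only a little. For hypercones the answer is always the square root of the deficit. We show that in higher codimension the answer is a power that depends on the cone. We identify this power for every cone with a smooth link.

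For Lawson cones the quadratic inequality is due to De Philippis and Maggi \cite{DM} and Liu \cite{Liu}. Niu proved it for regular hypercones \cite{Niu1}, and then for all minimizing hypercones \cite{Niu2} by means of Wang's foliation \cite{Wang}. These arguments need the two sides of a hypersurface. In higher codimension, Inauen and Marchese \cite{IM} proved a quadratic inequality for smooth strictly stable submanifolds, building on White \cite{White}. Chodosh, Engelstein and Spolaor \cite[Theorem~1.7]{CES} obtained a power inequality for smooth stable hypersurfaces in analytic metrics. Dimler \cite{Dim} studied strict stability of cones in every codimension. Theorem~\ref{thm:main} allows a singular vertex and any multiplicities. It needs no calibration, strict stability or integrability.

\medskip

A simple example shows what changes. The curve $\{z_1^q+z_2^q=\lambda^q\}$ in $\mathbb C^2$ is at flat distance at least $c\lambda^3$ from the cone $\{z_1^q+z_2^q=0\}$ in the unit ball. Near the unit sphere the two are only $\lambda^q$ apart. Joining them there costs mass $O(\lambda^{2q})$. So no exponent below $2q/3$ is possible. We prove that entire minimizers of this kind are the only obstruction, for every cone with a smooth link. For a complex hypersurface cone of real dimension $n$ and degree $q$, the quadratic inequality holds exactly when $q\leq n$ (Theorem~\ref{thm:complex}). By comparison, strict stability holds exactly when $q<n/2$ \cite[Proposition~1.3]{Dim}.

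Every two-dimensional minimizing cone has a smooth link, so the result covers all of them. Cones with a translation symmetry satisfy the quadratic inequality whatever their singular set (Proposition~\ref{prop:cyl}). We do not treat cones of higher codimension that have a singular link and no such symmetry. When $\kappa_\C\geq n+1$, we do not decide in general whether the limiting exponent is itself admissible.

\medskip

The proof begins with a penalization, as in \cite{CL,IM}. This replaces the competitor by an almost minimizer. The new current may still be branched at every scale, so it need not be a graph over the cone. The main step is an estimate that bounds its height between two scales by its height at those scales. The estimate comes from a convexity formula in the spirit of Almgren's frequency \cite{Alm} and Monneau's formula \cite{Mon}. The closest earlier arguments are the planar frequency of Krummel and Wickramasekera \cite{KW} and the unique continuation theorem of Brena and Decio \cite{BD}. Both study a minimizer near one point, relative to a plane or a smooth minimal submanifold. Here the reference is a singular cone, and we need all scales, with constants polynomial in the decay rate.

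Section~\ref{sec:main} deduces the theorems from this estimate and some local bounds. Section~\ref{sec:proof} proves them.

\section{The main theorem}\label{sec:main}

Let $2\leq n<N$. A \emph{cycle} is a locally integral $n$-current in $\R^N$ without boundary. Let $\C\neq0$ be an area-minimizing cone such that $M=\spt\C\setminus\{0\}$ is a smooth embedded submanifold. The components of $M$ may carry any multiplicities. Set
\[
 d(x)=\dist(x,\spt\C),\qquad s(x)=d(x)/|x|,\qquad
 D_R(S)=\|S\|(\overline B_R)-\|\C\|(\overline B_R).
\]
For a compactly supported cycle $Z$, let $\F(Z)$ be the least mass of an integral current with boundary $Z$. For boundaries of sets, $\F$ is the volume of the symmetric difference.

We say that a cycle $T\neq\C$ \emph{has rate} $\kappa>0$ if it is area minimizing in $\R^N$ with bounded mass ratios, $R^{-1}T\to\C$ as $R\to\infty$, and $s=O(|x|^{-\kappa})$ on $\spt T$ as $|x|\to\infty$. Let $\kappa_\C$ be the supremum of all such rates. Translates of $\C$ show that $\kappa_\C\geq1$.

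\begin{theorem}\label{thm:main}
The number $\kappa_\C$ is finite. Set $p_\C=\max\{2,2\kappa_\C/(n+1)\}$. For every $p>p_\C$ there is $c>0$ such that
\begin{equation}\label{eq:main}
 \frac{D_R(S)}{R^n}\geq c\,\min\left\{\frac{\F(S-\C)}{R^{n+1}},1\right\}^p
\end{equation}
for all $R>0$ and all cycles $S$ with $\spt(S-\C)\subset\overline B_R$. If $\kappa_\C<n+1$, this also holds with $p=2$. It fails for every $p<p_\C$.
\end{theorem}

\begin{theorem}\label{thm:complex}
Suppose in addition that $\C$ is a positive holomorphic chain.
\begin{enumerate}
\item[(a)] If $\spt\C$ is the common zero set of homogeneous polynomials of degree at most $q$, then $\kappa_\C\leq\max\{q,n/2\}$.
\item[(b)] Suppose $\spt\C=\{f=0\}$, where $f$ is homogeneous of degree $q$ and $\nabla f\neq0$ on $M$. Then $p_\C=\max\{2,2q/(n+1)\}$, and \eqref{eq:main} holds with $p=2$ if and only if $q\leq n$.
\end{enumerate}
\end{theorem}

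We first collect the tools. A cycle $S$ is \emph{$\Omega$-minimal} in a ball $B$ if $\|S\|(B)\leq\|S+\partial V\|(B)+\Omega\M(V)$ for every integral $V$ with compact support in $B$. In that case
\begin{equation}\label{eq:firstvar}
 \Bigl|\int\diver_SX\,d\|S\|\Bigr|\leq\Omega\int|X^\perp|\,d\|S\|
 \qquad(X\in C^1_c(B;\R^N)),
\end{equation}
where $\perp$ denotes the component normal to $S$. We call $S$ \emph{admissible at scale $R$} if it is $\Omega$-minimal in $B_{2R}$, with $\Omega R\leq1$ and $\|S\|(B_{2R})\leq2\|\C\|(B_{2R})$. Monotonicity then gives $\|S\|(B_r(x))\leq Cr^n$ for all balls in $B_{3R/2}$. A sequence with locally bounded mass and $\Omega\to0$ has a subsequence converging to a minimizer. Masses and supports converge locally as well. See \cite{Sim,DuS} for these facts.

The next lemma is known; compare \cite[Theorem~A.1]{DL}.

\begin{lemma}\label{lem:unique}
An area-minimizing cycle $T$ that equals $\C$ outside a compact set equals $\C$.
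\end{lemma}

\begin{proof}
By Almgren's theorem \cite{Alm,DS}, $\spt T$ is an analytic submanifold outside a closed set of dimension at most $n-2$. So the restriction of $T$ to a component $Y$ of the regular set is a cycle. If $Y$ were bounded, deleting it would lower the mass. Hence $Y$ shares an open set with $M$. Since $M$ is analytic and $Y\setminus\{0\}$ is connected, $Y\subset\spt\C$. The constancy theorem gives $T=\C$.
\end{proof}

Fix a small $\delta_0>0$ so that the nearest point projection $\pi$ onto $M$ is smooth on $U=\{x\neq0:s<2\delta_0\}$. Let $\vec\tau(x)$ orient $M$ at $\pi(x)$. On $U$, write
\[
 z=x-\pi(x),\qquad \theta=|\vec S-\vec\tau|,\qquad
 J=\langle\pi^*\mathrm{vol}_M,\vec S\rangle=1-\tfrac12\theta^2+O(s^2).
\]
For $\zeta:M\to[0,1]$, set $\Psi_\zeta(x)=x-\zeta(\pi(x))z$. We say that $S$ \emph{lies over $\C$} in an annulus $\mathcal A$ if $s\leq\delta_0$ on $\spt S\cap\mathcal A$, and $\pi_\#(S\llcorner\mathcal A)$ has the multiplicities of $\C$ between the images of the two boundary spheres. By constancy, the second condition need only be checked on one subannulus.

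\paragraph{Local bounds.}
Let $0<w\leq1/100$ and $\Sigma_a=\{|\log|x||<a\}$. Suppose that $S$ is admissible at a scale $R\geq1$ and lies over $\C$ in $\Sigma_{4w}$. Suppose also that $s+\Omega\leq h\leq c_0w^2$ on $\spt S\cap\Sigma_{4w}$. Then
\begin{gather}
 \sup_{\spt S\cap\Sigma_{w/4}}s\leq Cw^{-n}\int_{\Sigma_{w/2}}s\,d\|S\|+C\Omega,\label{eq:mean}\\
 \int_{\Sigma_{2w}}\theta^2\,d\|S\|\leq Cw^{-1}h^2,\qquad
 \int_{\Sigma_{2w}}\theta^4\,d\|S\|\leq Cw^{-1}h^{2+\sigma}.\label{eq:tilt}
\end{gather}
The constants $c_0,\sigma\in(0,1)$ and $C$ depend only on $\C$. We prove these bounds in Subsection~\ref{sec:local}.

\paragraph{The estimate between two scales.}
There is $L=L(\C)$, with $2^{-L}<\delta_0$, that has the following property. Let $\kappa\geq n$ and $0<\rho<R/2$. Suppose that $S$ is admissible at scale $R$ and lies over $\C$ in $\mathcal A=\{\rho<|x|<R\}$. Suppose that on $\spt S\cap\mathcal A$
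\begin{equation}\label{eq:hyp}
 s\leq\delta\leq\kappa^{-L},\qquad s\leq\eps\ \text{ where }|x|>R/2,\qquad \Omega R\leq\eps.
\end{equation}
Then on $\spt S\cap\mathcal A$
\begin{equation}\label{eq:two}
 s(x)\leq\kappa^L\Bigl[\delta\Bigl(\frac{\rho}{|x|}\Bigr)^\kappa+\eps\Bigl(\frac R{|x|}\Bigr)^\kappa\Bigr].
\end{equation}
This is Proposition~\ref{prop:two}. In the rest of this section, constants may also depend on a fixed rate $\kappa$ and a fixed cycle $T$.

\begin{proof}[Proof that $\kappa_\C<\infty$]
Let $T$ have a rate larger than $\kappa\geq n$. By monotonicity, $T$ is admissible at every scale with $\Omega=0$. Letting $R\to\infty$ in \eqref{eq:two} gives, on $\spt T$,
\begin{equation}\label{eq:entire}
 s\leq\kappa^{-L}\text{ for }|x|>\rho\quad\Longrightarrow\quad s\leq(\rho/|x|)^\kappa\text{ for }|x|>\rho.
\end{equation}

First, no $T$ has every rate. Otherwise, set $\delta_j=2^{-j}n^{-L}$ and apply \eqref{eq:entire} with $\kappa=\delta_j^{-1/L}$. If $s\leq\delta_j$ outside $\overline B_\rho$, then $s\leq\delta_{j+1}$ outside $\overline B_{\rho e^{\ell_j}}$, where $\ell_j=\delta_j^{1/L}\log(2/\delta_j)$. Since $\sum\ell_j<\infty$, we get $s=0$ outside a ball. So $T=\C$ there, which contradicts Lemma~\ref{lem:unique}.

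Now suppose that $T_j$ has rate $\kappa_j\to\infty$. Some point of $\spt T_j$ has $s\geq n^{-L}$. Otherwise \eqref{eq:entire} with $\rho\downarrow0$ would give $T_j=\C$. Dilate $T_j$ so that the farthest such point lies on $\partial B_1$. Then $s\leq|x|^{-n}$ for $|x|>1$. For each $\kappa\geq n$, a second use of \eqref{eq:entire} gives $s\leq(\rho_\kappa/|x|)^\kappa$ for $|x|>\rho_\kappa=\kappa^{L/n}$ and large $j$. A subsequence converges to a minimizer $T$ that satisfies all these bounds and lies over $\C$ outside $B_2$. Thus $R^{-1}T\to\C$. Its support contains a point with $s\geq n^{-L}$, so $T\neq\C$. Hence $T$ has every rate, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main}]
Fix $\kappa>\max\{\kappa_\C,n\}$ with $\kappa\neq n+1$. By scaling, take $R=1$. Let $S_0$ be a competitor with $D_1(S_0)=\eps^2$. We show that for small $\eps$
\begin{equation}\label{eq:goal}
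 \F(S_0-\C)\leq C\bigl(\eps+\eps^{(n+1)/\kappa}\bigr).
\end{equation}
This suffices, because \eqref{eq:main} is trivial when $\eps$ is bounded below. If $\kappa_\C<n+1$, choose $\kappa<n+1$. If $p>p_\C$, choose $\kappa=p(n+1)/2$. By Lemma~\ref{lem:unique}, we may assume $\eps>0$.

\emph{Step 1: penalization.} Let $S$ minimize $D_8(S)+\eps\F(S-S_0)$ among cycles with $\spt(S-\C)\subset\overline B_8$. Then $S$ is $\eps$-minimal in $B_8$. Comparison with $S_0$ gives
\[
 0\leq D_8(S)\leq\eps^2,\qquad \F(S-S_0)\leq\eps.
\]
As $\eps\to0$, any limit of the currents $S$ has zero deficit. It equals $\C$ by Lemma~\ref{lem:unique}. So for small $\eps$, $S$ is admissible at scale $4$ and lies over $\C$ in $\{1<|x|<7\}$. Also, $s\to0$ on $\spt S$, locally uniformly in $B_8\setminus\{0\}$.

\emph{Step 2: the outer annulus.} Write $S-S_0=\partial V$ with $\M(V)\leq\eps$. By slicing, there is an annulus $\mathcal A'$ with inner radius in $(1,3/2)$ and outer radius in $(5,6)$ such that
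\[
 \partial(V\llcorner\mathcal A')=(S-\C)\llcorner\mathcal A'+Z,\qquad \M(Z)\leq C\eps.
\]
Comparison with $S-\partial(V\llcorner\mathcal A')$ gives $\|S\|(\mathcal A')\leq\|\C\|(\mathcal A')+C\eps$. Extend $\omega=(1-s)\langle\vec\tau,\cdot\rangle$ from $\{s\leq\delta_0\}$ to a Lipschitz form on $\overline{\mathcal A'}$. We have $\langle\omega,\vec S\rangle\leq1-s$ and $\langle\omega,\vec\C\rangle=1$. Therefore
\[
 \int_{\mathcal A'}s\,d\|S\|\leq\|S\|(\mathcal A')-(S\llcorner\mathcal A')(\omega)
 \leq C\eps-\bigl((S-\C)\llcorner\mathcal A'\bigr)(\omega)\leq C\eps.
\]
By \eqref{eq:mean}, $s\leq C\eps$ on $\spt S\cap\{2<|x|<4\}$.

\emph{Step 3: the inner scale.} Let $\rho$ be the largest value of $|x|$ at a point of $\spt S\cap B_4$ with $s\geq\kappa^{-L}$. Set $\rho=0$ if there is no such point. By Step~1, $\rho\to0$ as $\eps\to0$. Estimate \eqref{eq:two} gives
\[
 s\leq C(\rho^\kappa+\eps)|x|^{-\kappa}\qquad\text{on }\spt S\cap\{\rho<|x|<4\}.
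\]
We claim that $\rho^\kappa\leq\eps$ for small $\eps$. If this fails along a sequence, a subsequence of $\rho^{-1}S$ converges to an entire minimizer $T$ with bounded mass ratios. Outside $B_2$, it lies over $\C$ and satisfies $s\leq C|x|^{-\kappa}$. Its support has a point with $s\geq\kappa^{-L}$. So $T$ has rate $\kappa>\kappa_\C$, which is impossible. With $\lambda=\eps^{1/\kappa}$, we conclude that $d\leq C\eps|x|^{1-\kappa}$ on $\spt S\cap\{\lambda<|x|<4\}$.

\emph{Step 4: filling.} Take a radial $\zeta$ supported in $\{\lambda<|x|<3\}$, equal to one on $\{2\lambda\leq|x|\leq2\}$, with $|\nabla\zeta|\leq C/|x|$. Extend $\Psi_\zeta$ by the identity to the rest of $\spt S$. The straight homotopy from $S$ to $(\Psi_\zeta)_\#S$ has mass at most
\[
 C\int_{\lambda<|x|<4}d\,d\|S\|\leq C(\eps+\lambda^{n+1}).
\]
The new cycle equals $\C$ in $\{3\lambda<|x|<2\}$. The part of its difference with $\C$ in $\overline B_{3\lambda}$ is a cycle of mass at most $C\lambda^n$. This part bounds a cone of mass at most $C\lambda^{n+1}$. Together with $V$, these currents give $W$ with $\partial W=S_0-\C$ in $B_2$ and $\M(W)\leq C(\eps+\lambda^{n+1})$. Slice $W$ at a radius in $(1,2)$ and fill the slice by a cone. This proves \eqref{eq:goal}.
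\end{proof}

\begin{proof}[Proof that $p_\C$ is optimal]
Graphs of $tu$, with $u\neq0$ a compactly supported normal field on $M$, have deficit $O(t^2)$ and flat distance at least $ct$. So $p\geq2$ is necessary.

Let $T$ have rate $\kappa$ and let $R$ be large. Set $\mathcal Z=\{x\in U:R<|\pi(x)|\leq2R\}$. Let $\mathcal I$ be the bounded part of $\spt T\setminus\mathcal Z$. Take a radial $\zeta$ that passes from $0$ to $1$ inside $\{R<|x|<2R\}$, with $|\nabla\zeta|\leq C/R$. By \eqref{eq:tilt},
\[
 \int_{\mathcal Z}(\theta^2+s^2)\,d\|T\|\leq CR^{n-2\kappa}.
\]
The Jacobians of $\Psi_\zeta$ and $\Psi_{1-\zeta}$ along $T$ are at most $1+C(\theta^2+s^2)$; see \eqref{eq:jac}. So both maps raise the mass of $T\llcorner\mathcal Z$ by at most $CR^{n-2\kappa}$. The formula for $J$ gives $\|T\|(\mathcal Z)=\|\C\|(\mathcal Z)+O(R^{n-2\kappa})$. Comparing $T\llcorner(\mathcal I\cup\mathcal Z)$ with $\C\llcorner B_R+(\Psi_{1-\zeta})_\#(T\llcorner\mathcal Z)$, we obtain $\|T\|(\mathcal I)\leq\|\C\|(B_R)+CR^{n-2\kappa}$. Hence the cycle
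\[
 T_R=T\llcorner\mathcal I+(\Psi_\zeta)_\#(T\llcorner\mathcal Z)+\C\llcorner(\R^N\setminus B_{2R})
\]
satisfies
\begin{equation}\label{eq:cut}
 T_R=T\text{ in }B_R,\qquad D_{3R}(T_R)\leq CR^{n-2\kappa}.
\end{equation}
Testing with one fixed form shows that $\F(T_R-\C)\geq c>0$. Thus \eqref{eq:main} forces $p(n+1)\geq2\kappa$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Suppose that $T$ has rate $\kappa>\max\{q,n/2\}$. Let $\varphi$ be the K\"ahler calibration of $\C$. By \eqref{eq:cut},
\[
 \int_{B_R}(1-\langle\varphi,\vec T\rangle)\,d\|T\|\leq D_{3R}(T_R)\longrightarrow0.
\]
So $T$ is calibrated, and it is a holomorphic chain by King's theorem \cite{King}. (Compare \cite{EFM}, where entire minimizing surfaces in $\R^4$ are shown to be algebraic.) Each defining polynomial is $O(|x|^qs)$, so it tends to zero at infinity on $\spt T$. By the maximum principle it vanishes on $\spt T$. Constancy gives $T=\C$, a contradiction. This proves (a).

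In (b), $|f|$ is comparable to $|x|^qs$. So the positive holomorphic chain $T=\C-[\![f=0]\!]+[\![f=1]\!]$ has rate $q$. With (a) and Theorem~\ref{thm:main}, this settles everything except the failure of $p=2$ when $q=n+1$. In that case $d$ is comparable to $|x|^{-n}$ on $\{f=1\}$ at infinity. Test $T_R-\C$ with the form $\xi\,d(x)\langle\vec\tau,\cdot\rangle$. Here $\xi$ is a cutoff supported in $U\cap\{R_0<|x|<R\}$, with $R_0$ large and fixed, and $|\nabla\xi|\leq C/|x|$. The exterior derivative of this form is bounded independently of $R$. Hence $\F(T_R-\C)\geq c\log R$. By \eqref{eq:cut}, the quadratic inequality fails.
\end{proof}

For cones with a symmetry there is a direct argument, and the link plays no role.

\begin{proposition}\label{prop:cyl}
Every area-minimizing cone $\C=\C_0\times\R$ satisfies \eqref{eq:main} with $p=2$, whatever its singular set.
\end{proposition}

\begin{proof}
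Take $R=1$. Let $v$ be the unit vector along $\R$, and let $K=\overline B^{N-1}_1\times[-1,1]$. Almost every slice of $S$ orthogonal to $v$ is a competitor for the minimizing cone $\C_0$. By the coarea formula,
\[
 D_1(S)\geq\int_K(1-|v^\top|)\,d\|S\|\geq\frac12\int_K|v^\perp|^2\,d\|S\|.
\]
Project $S-\C$ along $v$ and fill the image by a cone. Since $v$ is tangent to $\C$, this gives $\F(S-\C)\leq2\int_K|v^\perp|\,d\|S\|$. Now apply Cauchy--Schwarz.
\end{proof}

\section{Proof of the estimate between two scales}\label{sec:proof}

It remains to prove the local bounds and the following statement.

\begin{proposition}\label{prop:two}
If $L$ is large, depending only on $\C$, then \eqref{eq:hyp} implies \eqref{eq:two}.
\end{proposition}

\subsection{Ideas of the proof}\label{sec:convex}

Consider first a Jacobi field $u$ on $M$ that is a sum of orthogonal homogeneous modes. The mean square of $u/|x|$ on the sphere of radius $e^t$ is a positive combination of exponentials in $t$. After multiplication by $e^{2\kappa t}$ it is still convex. So it is controlled by its values at the two ends of an interval. We prove this convexity for the current itself, up to small errors. For now we assume \eqref{eq:mean} and \eqref{eq:tilt}.

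We begin with a pointwise identity. Let $\Pi$ and $\Pi_S$ be the orthogonal projections onto the tangent planes of $M$ at $\pi(x)$ and of $S$ at $x$. Let $A_z$ be the shape operator of $M$ in the direction $z$. Then $|A_z|\leq Cs$, $\tr A_z=0$ and $D\pi=(I-A_z)^{-1}\Pi$. Define the unoriented tilt $e=n-\tr(\Pi\Pi_S)$. On the range of $\Pi$, the map $\Pi\Pi_S$ has eigenvalues in $[0,1]$ and determinant $(1-\theta^2/2)^2$. Hence $e\leq n\theta^2$ and $e=\theta^2+O(\theta^4)$. Expanding $(I-A_z)^{-1}$ gives
\begin{align}
 \diver_Sz&=e-|A_z|^2+O(se+s^3),\label{eq:divz}\\
 J&=(1-\tfrac12\theta^2)\bigl(1+\tfrac12|A_z|^2+O(s^3)\bigr).\notag
\end{align}
Therefore
\begin{equation}\label{eq:euler}
 \diver_Sz=2(1-J)+O(\theta^4+s\theta^2+s^3).
\end{equation}
Since $\pi(x)$ is tangent to the cone, we also have
\begin{equation}\label{eq:cone}
 z\cdot x=d^2,\qquad |\pi(x)|^2=(1-s^2)|x|^2,\qquad |x^\perp|\leq C(\theta+s)|x|.
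\end{equation}

\paragraph{The setting.}
Scale so that $R=1$. We may assume $\eps<\delta$, since otherwise \eqref{eq:two} is trivial. We write $X\lesssim Y$ if $X\leq\kappa^CY$, with $C$ depending only on $\C$ and not on $L$. Since $\kappa\geq2$, this absorbs ordinary constants. Let $A$ be the supremum of $s|x|^\kappa$ on $\spt S\cap\mathcal A$. Suppose for contradiction that
\begin{equation}\label{eq:contra}
 A>\kappa^L(\delta\rho^\kappa+\eps).
\end{equation}
Choose $x_0$ in this set with $s(x_0)|x_0|^\kappa\geq A/2$, and put $t_0=\log|x_0|$. Set $w=1/(100\kappa)$ and $b=-1/4$. Define $a$ by $\delta e^{\kappa a}=\kappa^{-L/2}A$. For $L\geq4$, \eqref{eq:hyp} and \eqref{eq:contra} give
\[
 \log\rho+4w<a<t_0\leq-\log2<b.
\]
Write $t=\log|x|$ and $\mu(\tau)=\min\{\delta,Ae^{-\kappa\tau}\}$. For $\tau\in[a,b]$ we have $s+\Omega|x|\leq C\mu(\tau)$ on $\spt S\cap\{|t-\tau|<4w\}$. For large $L$, this is small enough to apply the local bounds after dilation. They give
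\begin{equation}\label{eq:error}
\begin{split}
 \mathcal E(\tau)&:=\int_{|t-\tau|<2w}\bigl[\theta^4+s\theta^2+s^3+\Omega|x|(\theta+s)\bigr]\,d\|S\|\\
 &\lesssim e^{n\tau}\bigl(\mu(\tau)^{2+\sigma}+\eps e^\tau\mu(\tau)\bigr).
\end{split}
\end{equation}

\paragraph{Four identities.}
Fix a smooth $\eta:\R\to[0,1]$, supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$. Put $\phi(t)=\eta((\tau-t)/w)$ and $\langle F\rangle(\tau)=\int\phi F\,d\|S\|$. Then $\langle F\rangle'=-\int\phi'F\,d\|S\|$. Define
\begin{gather*}
 H=\langle s^2\rangle,\qquad
 P=\Bigl\langle\frac{z\cdot x^\perp}{|x|^2}\Bigr\rangle,\qquad
 K=\Bigl\langle\frac{|x^\perp|^2}{|x|^2}\Bigr\rangle,\\
 G=\langle1-J\rangle,\qquad m=\langle1\rangle-\int\phi\,d\|\C\|.
\end{gather*}
We write $X\simeq Y$ if $|X-Y|+|X'-Y'|\lesssim\mathcal E$ on $[a,b]$. Differentiating in $\tau$ only replaces $\phi$ by $-\phi'$. So each computation below also controls the derivative of its error.

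Using \eqref{eq:cone}, we compute
\begin{align*}
 \diver_S(\phi x)&=n\phi+\phi'\Bigl(1-\frac{|x^\perp|^2}{|x|^2}\Bigr),\\
 \diver_S(\phi z)&=\phi\diver_Sz+\phi'\Bigl(s^2-\frac{z\cdot x^\perp}{|x|^2}\Bigr),\\
 \diver_S(\phi s^2x)&=(n\phi+\phi')s^2-2\phi\frac{z\cdot x^\perp}{|x|^2}+(2\phi-\phi')s^2\frac{|x^\perp|^2}{|x|^2}.
\end{align*}
Insert these fields in \eqref{eq:firstvar}. For the first, subtract $\int(n\phi+\phi')\,d\|\C\|=0$. For the second, use \eqref{eq:euler}. We obtain
\begin{equation}\label{eq:three}
 nm-m'+K'\simeq0,\qquad 2G-H'+P'\simeq0,\qquad H'\simeq nH-2P.
\end{equation}
Since $S$ lies over $\C$, the identity for $|\pi(x)|$ in \eqref{eq:cone} gives
\[
 \int\phi\,d\|\C\|=\int\phi\bigl(t+\tfrac12\log(1-s^2)\bigr)J\,d\|S\|.
\]
Taylor expansion yields the fourth identity, $m\simeq G-H'/2$. With the second identity in \eqref{eq:three}, it gives $2m\simeq-P'$. The first identity then says that
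\[
 \Gamma:=P'-nP+2K\qquad\text{satisfies}\qquad |\Gamma'|\lesssim\mathcal E.
\]
On the shell around $\tau=b$ we have $s+\Omega\leq2\eps$. So \eqref{eq:tilt} and \eqref{eq:cone} give $|\Gamma(b)|\lesssim\eps^2$.

\paragraph{Convexity.}
Set $y(\tau)=e^{(2\kappa-n)\tau}H(\tau)$. Differentiate twice, using $H'\simeq nH-2P$ and the definition of $\Gamma$. This gives
\begin{equation}\label{eq:convex}
 e^{(n-2\kappa)\tau}y''=4\Bigl\langle\frac{|x^\perp-\kappa z|^2}{|x|^2}\Bigr\rangle-2\Gamma+\mathcal E_1,\qquad |\mathcal E_1|\lesssim\mathcal E,
\end{equation}
because the bracket equals $K-2\kappa P+\kappa^2H$. Hence
\[
 -y''(\tau)\lesssim e^{(2\kappa-n)\tau}\Bigl(\mathcal E(\tau)+\eps^2+\int_\tau^b\mathcal E\Bigr)
 \lesssim A^2\mu(\tau)^\sigma+\eps Ae^\tau.
\]
The last step uses \eqref{eq:error}, $\kappa\geq n$, $\eps\leq A$, the bound $\mu\leq Ae^{-\kappa\tau}$, and the fact that $\mu$ is nonincreasing. By the choice of $a$,
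\[
 \mu(\tau)\leq\delta\kappa^{L/2}e^{-\kappa(\tau-a)}\leq\kappa^{-L/2}e^{-(\tau-a)}.
\]
At the two ends, $y(a)\lesssim\delta^2e^{2\kappa a}=\kappa^{-L}A^2$ and $y(b)\lesssim\eps^2$. The Green function of $[a,b]$ is at most $\min\{\tau-a,b-\tau\}$. Therefore
\[
 y(t_0)\leq\max\{y(a),y(b)\}+\int_a^b\min\{\tau-a,b-\tau\}(y'')_-\,d\tau
 \lesssim\kappa^{-\sigma L/2}A^2.
\]
On the other hand, \eqref{eq:mean} and Cauchy--Schwarz give $A^2\lesssim y(t_0)+\eps^2$. Thus $A^2\leq\kappa^{C-\sigma L/2}A^2$. This is false for large $L$, and Proposition~\ref{prop:two} follows.

\subsection{Almgren's approximation and the local bounds}\label{sec:local}

Assume the hypotheses of \eqref{eq:mean} and \eqref{eq:tilt}. Here $|x|$ is comparable to one. For small $\delta_0$, \eqref{eq:divz} gives
\begin{equation}\label{eq:sub}
 \diver_Sz\geq e/2-Cd^2.
\end{equation}

\begin{proof}[Proof of \eqref{eq:mean}]
Take a ball $B_r(x)$ with $r=cw$ and $x\in\spt S\cap\Sigma_{w/4}$. The function $g=d^2+\Omega^2r^4$ has gradient $2z$. By \eqref{eq:firstvar} and \eqref{eq:sub}, it satisfies $\Delta_Sg\geq-Cr^{-2}g$ weakly in this ball. The mean value inequality \cite{All,MS} bounds $g$ by its average on every smaller concentric pair of balls in $B_r(x)$. The usual interpolation lowers the exponent and gives $g(x)^{1/2}\leq Cr^{-n}\int_{B_r(x)}g^{1/2}\,d\|S\|$. This implies \eqref{eq:mean}.
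\end{proof}

We next record a Jacobian bound. If $|\nabla\zeta|\leq C/r$ and $d\leq r\leq1$, then
\begin{equation}\label{eq:jac}
 |(\Lambda^nD\Psi_\zeta)\vec S|\leq1+C(e+d^2/r^2).
\end{equation}
Indeed, $D\Psi_\zeta=\Pi+(1-\zeta)\Pi^\perp+E$, with $|E|\leq Cd/r$ and $\tr(\Pi E)=O(d^2)$. The map $\Pi+(1-\zeta)\Pi^\perp$ is a contraction. Expand the squared Jacobian in $E$. The linear term is even in $\vec S$, and it equals $2\tr(\Pi E)$ when $\vec S=\pm\vec\tau$. So it is $O(d^2+|E|\sqrt e)$ in general. The other terms are $O(|E|^2)$. This proves \eqref{eq:jac}.

\begin{proof}[Proof of the first bound in \eqref{eq:tilt}]
Let $p\in M\cap\Sigma_{3w}$ and $h\leq r\leq cw$. Use $X=\xi^2z$ in \eqref{eq:firstvar}, where $\xi$ is a cutoff at scale $r$. Since $|z^\top|\leq d\sqrt e$, \eqref{eq:sub} gives
\[
 \int_{B_{10r}(p)}e\,d\|S\|\leq Cr^{n-2}h^2.
\]
To control the oriented tilt we use minimality. Let $\zeta$ equal one on $M\cap B_{2r}(p)$ and vanish outside $B_{4r}(p)$. The map $\Psi_\zeta$ preserves the fibers of $\pi$. It sends the part of $S$ over $M\cap B_{2r}(p)$ to $\C\llcorner B_{2r}(p)$. The straight homotopy has mass at most $Chr^n$. By $\Omega$-minimality and \eqref{eq:jac},
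\[
 \int_{\pi^{-1}(B_{2r}(p))}(1-J)\,d\|S\|\leq Cr^{n-2}h^2+C\Omega hr^n.
\]
Since $1-J=\theta^2/2+O(d^2)$, we obtain
\begin{equation}\label{eq:cacc}
 \int_{B_r(p)}\theta^2\,d\|S\|\leq Cr^{n-2}h^2.
\end{equation}
Now take $r=cw$ and cover the shell by $Cw^{1-n}$ such balls.
\end{proof}

For the second bound we use Almgren's approximation, in the form proved for $\Omega$-minimal currents by De Lellis, Spadaro and Spolaor \cite[Section~1]{DSS}. Let $T$ be $\Omega$-minimal and have no boundary in a cylinder of radius $4r\leq4$ over an $n$-plane. Suppose that it projects onto the base with multiplicity $Q$, and that its excess $E=\|T\|(\text{cylinder})/(\omega_n(4r)^n)-Q$ is small. Their theorem gives a $Q$-valued map $u$ on the disk $\mathsf B$ of radius $r$ and a closed set $\mathsf K\subset\mathsf B$. The current $T$ is the graph of $u$ over $\mathsf K$, $\operatorname{Lip}u\leq CE^\beta$, and
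\[
 |\mathsf B\setminus\mathsf K|+\Bigl|\|T\|(\mathsf B\times\R^{N-n})-Q\omega_nr^n-\frac12\int_{\mathsf B}|Du|^2\Bigr|
 \leq CE^\beta(E+r^2\Omega^2)r^n.
\]
Here $\beta\in(0,1]$, $C$ and the smallness threshold depend only on $n,N,Q$. Expanding the area of the graph over $\mathsf K$ shows that the mass of $T$ over $\mathsf B\setminus\mathsf K$ has the same bound. Over $\mathsf K$, the tilt is at most $CE^\beta$. So if $\vec\tau_0$ orients the base, then
\begin{equation}\label{eq:quartic}
 \int_{\mathsf B\times\R^{N-n}}|\vec T-\vec\tau_0|^4\,d\|T\|\leq CE^\beta(E+r^2\Omega^2)r^n.
\end{equation}

\begin{proof}[Proof of the second bound in \eqref{eq:tilt}]
We apply \eqref{eq:quartic} at the single scale $r=h^{1-\gamma}$, with $\gamma=\beta/4$. For small $c_0$, we have $h\ll r\ll w$. Let $p\in M\cap\Sigma_{5w/2}$, and restrict $S$ to a ball about $p$ of radius between $7r$ and $8r$. The restriction is still $\Omega$-minimal. It lies within $C(h+r^2)\ll r$ of the tangent plane at $p$. Thus it has no boundary in the cylinder of radius $4r$ over that plane, and it projects with the multiplicity of $\C$ at $p$. Its excess satisfies
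\[
 E\leq C(\alpha+r^2),\qquad \alpha:=r^{-n}\int_{B_{8r}(p)}\theta^2\,d\|S\|\leq Ch^{2\gamma},
\]
by \eqref{eq:cacc}. In particular $E\leq Ch^{2\gamma}$ is small. Since $\theta\leq|\vec S-\vec\tau(p)|+Cr$, \eqref{eq:quartic} gives
\[
 r^{-n}\int_{B_r(p)}\theta^4\,d\|S\|\leq C\bigl(\alpha^{1+\beta}+r^{2+2\beta}+h^{2+2\gamma\beta}\bigr).
\]
Set $\sigma=2\gamma\beta$. Since $(1-\gamma)(2+2\beta)\geq2+\beta\geq2+\sigma$, the right side is at most $C(h^\sigma\alpha+h^{2+\sigma})$. Sum over a cover of $\spt S\cap\Sigma_{2w}$ by such balls with bounded overlap. The sum of the terms $r^n\alpha$ is at most $Cw^{-1}h^2$, by \eqref{eq:cacc} at scale $cw$. This proves the bound.
\end{proof}

All the estimates used in Section~\ref{sec:main} are now proved.

\end{document}
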